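\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\trel}{t_{\mathsf{rel}}}

\title{Anomalous Relaxation for Local Rewiring Dynamics\\ on Phylogenetic Trees and Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the local rewiring walk on phylogenetic trees with $n$ leaves, which picks an inner edge and re-pairs the four subtrees around it. We also study its planar version, the flip walk on triangulations of a convex $n$-gon. Aldous conjectured that their relaxation times have order $n^{3/2}$.

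We disprove the conjecture for both walks, by a power of $n$: the relaxation time is at least of order $n^{1+1/\sqrt2}=n^{1.707\ldots}$. Before this time, a walk started in equilibrium preserves almost all of its four-leaf subtrees. For the walk on phylogenetic trees we also prove an upper bound of order $n^{2-\varepsilon}$, for some $\varepsilon>0$. Its relaxation time is thus polynomially separated from both $n^{3/2}$ and $n^2$.

The lower bound uses a test function built from a killed branching process. The upper bound is a renormalisation argument.
\end{abstract}

\begin{quote}\small
\emph{Keywords:} relaxation time, mixing time, phylogenetic trees, nearest-neighbour interchange, triangulation flip walk, associahedron

\emph{MSC 2020 subject classifications:} 60J10; 60C05, 60J80, 05C81
\end{quote}

\tableofcontents

\section{Introduction}

\subsection{Model Set-Up}

A \emph{phylogenetic tree} on $[n]=\{1,\dots,n\}$ is an unrooted tree whose leaves are labelled by $[n]$ and whose other vertices have degree $3$. There are $(2n-5)!!$ such trees. Each has $2n-3$ edges, of which $n-3$ are \emph{inner}, that is, not incident to a leaf. We take $n\ge4$.

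Diaconis and Holmes \cite{DH98,DH02} encode these trees as perfect matchings, in which the matched pairs are siblings. They analyse the walk which re-pairs two uniformly chosen pairs. Olesker-Taylor \cite{OT21} proves cutoff when $k\ll n$ pairs are rewired at once. These moves take no account of the geometry of the tree. The elementary move in phylogenetic sampling is their local counterpart: the two sibling pairs which are rewired must be adjacent.

\begin{defn}[Nearest-Neighbour Interchange Walk]
An \emph{interchange} at an inner edge $e$ contracts $e$, and then expands the resulting vertex of degree $4$ in one of the two other ways. We identify the new edge with $e$. In each step, the \emph{nearest-neighbour interchange} (NNI) \emph{walk} chooses uniformly an inner edge and one of its two interchanges.
\end{defn}

\begin{defn}[Flip Walk]
The \emph{flip walk} moves on triangulations of a convex $n$-gon. In each step it chooses one of the $n-3$ diagonals uniformly, and replaces it by the other diagonal of the surrounding quadrilateral.
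\end{defn}

The dual of a triangulation is a phylogenetic tree whose leaves are the sides of the polygon. A flip is the interchange which preserves planarity. Both walks are irreducible and reversible with respect to the uniform distribution.

Throughout, $c$ and $C$ are positive universal constants whose values may change. The letter $T$ denotes a uniform phylogenetic tree on $[n]$, unless we say otherwise.

\subsection{Relaxation and Distance Definitions}

\begin{defn}[Relaxation Time]
The \emph{relaxation time} of a reversible chain is $\trel=1/(1-\lambda_2)$, where $\lambda_2$ is the second largest eigenvalue of its transition matrix.
\end{defn}

The total variation mixing time is at least $(\trel-1)\log2$; see \cite[Theorem~12.5]{LP17}. Our lower bounds therefore apply to it too.

For a function $f$ on trees and an inner edge $e$, let $\Gamma_ef(T)$ be the sum of $(f(T')-f(T))^2$ over the two interchanges $T'$ at $e$. Put
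\[
\D(f)=\E\sum_e\Gamma_ef(T),
\]
and let $\tau(n)$ be the least constant such that $\Var f\le\tau(n)\D(f)$ for all $f$. Set $\tau(2)=\tau(3)=0$. By the variational formula for $\lambda_2$, the NNI walk has
\begin{equation}\label{eq:tau}
\trel=4(n-3)\tau(n).
\end{equation}

\begin{defn}[Quartet Distance]
The subtree spanned by four leaves splits them into two pairs. This pairing is their \emph{quartet}. The \emph{quartet distance} $d_Q$ between two trees is the proportion of four-element sets of leaves on which their quartets differ. For triangulations, we use the dual trees.
\end{defn}

\subsection{Main Theorems}

Write
\[
\alpha=1+1/\sqrt2=1.7071\ldots.
\]
Aldous \cite{Ald03} conjectured that the relaxation times of these walks have order $n^{3/2}$. Our main result shows that this fails for each of them.

\begin{thm}[Anomalous Relaxation]\label{thm:main}
There are constants $c,C,\varepsilon>0$ such that the following hold for all $n\ge4$.
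\begin{enumerate}
\item[(i)] The NNI walk satisfies $c\,n^{\alpha}\le\trel\le C\,n^{2-\varepsilon}$.
\item[(ii)] The flip walk satisfies $\trel\ge c\,n^{\alpha}$.
\end{enumerate}
\end{thm}

The slow relaxation is not caused by rare states. It is visible in the macroscopic shape of a typical tree.

\begin{thm}[Persistence of Quartets]\label{thm:persist}
Let $(T_t)_{t\ge0}$ be either walk, started from the uniform distribution. Then
\[
\E\,d_Q(T_0,T_t)\le C\,(t/n^\alpha)^{1/\sqrt2}\quad\text{for all }t\ge0.
\]
\end{thm}

In particular, both walks are frozen in the quartet distance on the time scale $n^{3/2}$.

\begin{rmk}[What Remains Open]
We do not determine the true exponent, and we do not expect $\alpha$ to be optimal. Our value of $\varepsilon$ is very small. The upper bound concerns the relaxation time of the NNI walk only, since its proof uses non-planar moves.
\end{rmk}

\subsection{Related Previous Work}

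Non-local rewiring is well understood. Cutoff for the walks on matchings is proved in \cite{DH02,OT21}, and Teyssier \cite{Tey26} finds cutoff profiles for related conjugacy-invariant walks. For swaps along the edges of a fixed graph, see Alon \cite{Alo26} and Hermon, Kozma and Salez \cite{HKS26}. In our setting, the graph which restricts the moves is itself the state of the chain.

The flip walk goes back to Aldous \cite{Ald94}. Molloy, Reed and Steiger \cite{MRS99} prove polynomial mixing and a lower bound of order $n^{3/2}$. McShine and Tetali \cite{MT99} bound the mixing time by $O(n^5\log n)$, and Eppstein and Frishberg \cite{EF23} by $O(n^3\log^3n)$. Alev, Frishberg, Sarantis and Tetali \cite{AFST26} obtain $n^2$ up to logarithmic factors. To our knowledge, the lower bound $n^{3/2}$ had not been improved.

For phylogenetic trees, the chain which removes and reinserts one leaf has relaxation time of order $n^2$, by work of Aldous \cite{Ald00} and Schweinsberg \cite{Sch02}. For nearest-neighbour interchange, the best upper bound known to us is the $O(n^4)$ of Spade, Herbei and Kubatko \cite{SHK14}, for rooted trees. Theorem~\ref{thm:main} shows that interchanges relax polynomially faster than leaf moves.

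\section{Outline of Approach and Comparison with Earlier Work}

The two bounds have separate proofs. The upper bound is developed in \S\ref{sec:red}--\S\ref{sec:paths} and concluded in \S\ref{sec:upper}. The lower bound needs only \S\ref{sec:forests}, \S\ref{sec:branch} and \S\ref{sec:lower}.

\paragraph{\S\ref{sec:red}: Reduced Trees.}
We mark $k$ leaves. We record the tree which they span, and the set of unmarked leaves carried by each of its edges. The remaining randomness lives in pieces of size about $n/k$, to which an induction hypothesis applies.

\paragraph{\S\ref{sec:angle}: Decorrelation.}
We show that resampling these pieces, together with interchanges in a finer reduced tree, controls the whole variance. The constant in front of the first of these terms does not depend on $k$.

\paragraph{\S\ref{sec:paths}: Bundling.}
An interchange in a reduced tree requires a long path to be emptied of its hanging subtrees. We move them off in bundles. Bundles of different sizes are assembled at different distances from the end of the path, so they load different edges. Averaging over the size gains a logarithm, which the induction turns into a power.

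\paragraph{\S\ref{sec:branch}: A Killed Branching Process.}
The quartet of four leaves changes only when the path between its two branch points has length one. This has probability of order $n^{-1/2}$, which gives the bound $n^{3/2}$. The indicator of the quartet is a wasteful test function, however, and so is any function of the length of this path. To shorten the path substantially, large hanging subtrees must meet. Each such meeting is itself a change of quartet at a smaller scale. We encode this hierarchy by a Yule process, and measure the path by a survival probability.

\paragraph{Comparison with earlier work.}
The lower bound of \cite{MRS99} comes from a bottleneck. By \cite{EF23}, the conductance of the flip walk has order $n^{-3/2}$ up to a logarithm, so no bottleneck can give Theorem~\ref{thm:main}(ii). Recursive decompositions are central to \cite{EF23,AFST26}; ours uses random marks in place of a central triangle. Our path counting follows Diaconis and Saloff-Coste \cite{DSC93}. The Lipschitz argument in \S\ref{sec:angle} is a variant of Chen's contraction bound \cite[Theorem~13.1]{LP17}. Deriving a power law from an inequality between scales is familiar from the work of Barlow and Bass \cite{BB90} on the Sierpi\'nski carpet.

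\section{Reductions and Counting}\label{sec:red}

\subsection{Forests}\label{sec:forests}

A \emph{forest} on a finite set $L$ is a sequence of rooted binary trees, with unordered children, whose leaf sets partition $L$. Its \emph{length} is the number of trees. Hang these trees, in order, from the interior vertices of a path. This identifies forests on $L$ with phylogenetic trees on $L$ and two extra leaves.

Hence there are $(2m-1)!!$ forests when $|L|=m$. A new leaf can be attached to any of the $2m+1$ edges, as in R\'emy's construction \cite{Rem85}. So the restriction of a uniform forest to a subset of its leaves is uniform.

In generating functions, a structure on $m$ labelled leaves has weight $(z/2)^m/m!$. Rooted trees then have generating function
\[
B(z)=1-\sqrt{1-z},
\]
which solves $B=z/2+B^2/2$. Forests have generating function $(1-B)^{-1}=(1-z)^{-1/2}$.

\begin{lem}[Uniform Forests]\label{lem:forest}
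Let $\ell$ be the length of a uniform forest on $m$ leaves.
\begin{enumerate}
\item[(i)] We have $\E\,\ell^2\le4m+2$.
\item[(ii)] Condition on $\ell\ge1$, and let $0\le h\le\ell$. The expected number of vertices at depth $h$ in any specified tree of the forest is at most $2$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\sum_\ell(\ell+1)(\ell+2)B^\ell=2(1-z)^{-3/2}$. Comparing coefficients with $(1-z)^{-1/2}$ gives $\E(\ell+1)(\ell+2)=4m+2$. This proves (i).

By Lagrange inversion, the number of forests of length $\ell$, for $1\le\ell\le m$, is
\[
\varphi(\ell)=\frac{\ell\,(2m-\ell-1)!}{2^{m-\ell}(m-\ell)!}.
\]
Thus, for $\ell<m$,
\[
\frac{\varphi(\ell+1)}{\varphi(\ell)}=\frac{\ell+1}{\ell}\cdot\frac{2(m-\ell)}{2m-\ell-1}\le\frac{\ell+1}\ell.
\]
Distinguish a vertex at depth $h$ in the specified tree, and cut along the path to it. This gives a bijection with forests of length $\ell+h$. So the expectation in (ii) is $\varphi(\ell+h)/\varphi(\ell)\le(\ell+h)/\ell\le2$.
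\end{proof}

\subsection{From Trees to Loaded Trees}

\begin{defn}[Loaded Tree]
Let $S\subseteq[n]$ be a set of at least five \emph{marks}. The \emph{reduced tree} $T|_S$ is the subtree spanned by $S$, with vertices of degree $2$ suppressed. Each edge $a$ of $T|_S$ is a path in $T$ with a forest hanging from its interior. The path and the forest together form the \emph{part} over $a$. The leaf set $L_a$ of the forest is the \emph{load} of $a$. The \emph{loaded tree} is
\[
\C_S(T)=\bigl(T|_S,(L_a)_a\bigr).
\]
\end{defn}

The probability of a given loaded tree is proportional to
\begin{equation}\label{eq:weight}
\prod_a(2|L_a|-1)!!.
\end{equation}
Given $\C_S$, the forests are independent and uniform.

A \emph{loaded interchange} is an interchange of the reduced tree in which every edge keeps its load. It preserves \eqref{eq:weight}. Define $\Gamma_b$ on functions of loaded trees using the two loaded interchanges at $b$, and put
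\[
f_S=\E[f\mid\C_S]\quad\text{and}\quad\D_S(f)=\E\sum_b\Gamma_bf_S,
\]
where $b$ runs over the inner edges of $T|_S$.

\subsection{Local Estimates}

Edges of a reduced tree are at distance one if they share a vertex. For an edge $e$ of $T$, let $a_S(e)$ be the edge of $T|_S$ whose part contains $e$. Put
\[
M_S(T,e)=4+\sum_{a:\ \operatorname{dist}(a,a_S(e))\le2}|L_a|.
\]
We write $\E_S$ for the average over all $S\subseteq[n]$ of a given size $k$, with $5\le k\le n$.

\begin{lem}[Size of a Neighbourhood]\label{lem:size}
For every tree $T$ and every edge $e$, we have $\E_SM_S(T,e)\le33n/k$.
\end{lem}

\begin{proof}
We may assume that $k<n$. Choose $x$ uniformly outside $S$, and put $S'=S\cup\{x\}$. If $x$ is counted in $M_S(T,e)$, then its pendant edge in $T|_{S'}$ is within distance $3$ of $a_{S'}(e)$. At most $1+4+8+16=29$ edges are that close. Given $S'$, the leaf $x$ is uniform in $S'$. So it is counted with probability at most $29/(k+1)$, and $\E_SM_S\le4+29n/k$.
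\end{proof}

\begin{lem}[Local Estimates]\label{lem:local}
Let $\beta\in(0,1]$, and suppose that $\tau(m)\le Am^\beta$ for all $m<n$. Then, for every $f$,
\begin{align}
\E_S\,\E\Var(f\mid\C_S)&\le A(33n/k)^\beta\,\D(f),\label{eq:loc1}\\
\E_S\,\D_S(f)&\le40A(33n/k)^\beta\,\D(f).\label{eq:loc2}
\end{align}
\end{lem}

\begin{proof}
Fix $S$. Given $\C_S$, the parts are independent uniform trees with $|L_a|+2<n$ leaves. An interchange at an inner edge of a part is an interchange of $T$. Tensorisation of the variance gives
\begin{equation}\label{eq:Mweight}
\E\Var(f\mid\C_S)\le A\,\E\sum_eM_S(T,e)^\beta\,\Gamma_ef.
\end{equation}

For an inner edge $b$ of $T|_S$, the \emph{region} of $b$ is the union of the parts over $b$ and its four neighbours. Let $L$ be the union of their loads. Group the pairs $(T,b)$ into classes by fixing $L$ and everything outside the region. Within a class, the region is a uniform phylogenetic tree on $L$ and its four terminal vertices. It has $|L|+4<n$ leaves.

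Within a class, let $\tilde f$ be the conditional mean of $f$ given the loaded tree. The value $f_S$ is the average of $\tilde f$ over the forests outside the region, and loaded interchanges at $b$ do not change their law. By Jensen's inequality, we may bound $\D_S(f)$ with $\tilde f$ in place of $f_S$. Loaded interchanges preserve the measure, so within a class
\[
\E\,\Gamma_b\tilde f\le8\Var\tilde f\le8\Var f\le8A(|L|+4)^\beta\,\E\sum_{e\text{ in the region}}\Gamma_ef.
\]
Each edge $e$ of $T$ lies in at most five regions, and each of these has $|L|+4\le M_S(T,e)$. So $\D_S(f)$ is at most $40$ times the right side of \eqref{eq:Mweight}.

Finally, $\E_SM_S(T,e)^\beta\le(33n/k)^\beta$ for every $(T,e)$, by Lemma~\ref{lem:size} and concavity.
\end{proof}

\section{Decorrelating Two Projections}\label{sec:angle}

\begin{prop}[Two-Scale Inequality]\label{prop:two}
For every $k_0\ge5$ there exist $k_1>k_0$ and $C_1<\infty$ with the following property. For all $n\ge k_1$, all sets $S_0\subset S_1\subseteq[n]$ of sizes $k_0$ and $k_1$, and all $f$,
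\[
\Var f\le32\,\E\Var(f\mid\C_{S_0})+C_1\D_{S_1}(f).
\]
\end{prop}

Call the edges of $T|_{S_0}$ \emph{coarse}, and those of $T|_{S_1}$ \emph{fine}. Let $\G$ record the load of the pendant fine edge at each mark of $S_1$, together with the unordered family of loads of the inner fine edges. It forgets the tree $T|_{S_1}$.

By \eqref{eq:weight}, we can resample $\C_{S_1}$ given $\G$ as follows. Draw a new uniform tree on $S_1$. Keep each pendant load with its mark, and move the inner loads by a uniform bijection between the old and new inner edges. All norms below are in $L^2$.

\begin{lem}[Decorrelation]\label{lem:angle}
If $k_1$ is large enough in terms of $k_0$, then every centred function $\phi$ of $\C_{S_0}$ satisfies $\|\E[\phi\mid\G]\|\le\frac12\|\phi\|$, for every $n\ge k_1$.
\end{lem}

\begin{proof}
Let $K\phi=\E[\E[\phi\mid\G]\mid\C_{S_0}]$. This is a self-adjoint Markov operator, and $\langle\phi,K\phi\rangle=\|\E[\phi\mid\G]\|^2$. We show that its eigenvalues on centred functions are at most $1/4$.

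\emph{Description of $K$.} Write $\C_{S_0}=(y,u)$. Here $y$ records the coarse tree and the coarse edge carrying each mark of $S_1\setminus S_0$. The vector $u$ records the coarse edge carrying each leaf outside $S_1$. If the coarse edge $a$ carries $m_a$ marks of $S_1\setminus S_0$, then its part contains $2m_a+1$ fine edges.

By \eqref{eq:weight}, given the fine tree, the remaining leaves are distributed over its edges by the Dirichlet--multinomial law with all parameters $1/2$. The aggregation property of this law gives the following description of a step of $K$.
\begin{itemize}
\item Draw the fine tree given $y$. Its conditional law does not depend on $u$.
\item Independently for each coarse edge $a$, draw a $\mathrm{Dirichlet}(\frac12,\dots,\frac12)$ vector $p(\cdot\mid a)$ on its fine edges. Each leaf outside $S_1$ which is carried by $a$ chooses a fine edge independently from $p(\cdot\mid a)$.
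\item Resample given $\G$, and read off the new state $(y',u')$.
\end{itemize}
The variable $y'$ has its stationary law, whatever $(y,u)$ is. Condition on the two fine trees, the vectors $p$ and the bijection; their joint law depends only on $y$. The leaves outside $S_1$ then move independently according to the stochastic matrix
\[
Q(a,a')=\sum_bp(b\mid a)\,\mathbf 1\{\text{the load of $b$ is moved into the part over $a'$}\}.
\]
Let $\delta$ be the largest total variation distance between two rows of $Q$.

\emph{The rows are close.} Condition on the old fine tree, on $p$, on the new coarse tree and on the new counts $m'_{a'}$. Put $P_{a'}=m'_{a'}/(k_1-k_0)$. The part over $a'$ contains $m'_{a'}$ pendant edges at marks of $S_1\setminus S_0$, and either $m'_{a'}$ or $m'_{a'}+1$ inner fine edges. Each of these two types is allocated by sampling without replacement, independently of the other.

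Hence the indicators defining $Q(a,a')$ have means $P_{a'}+O(1/k_1)$ and pairwise covariances $O(1/k_1)$. The only exception is a pendant edge at a mark of $S_0$, and the part over $a$ contains at most one of these. The implied constants depend only on $k_0$. It follows that, given $y$,
\[
\E\bigl(Q(a,a')-P_{a'}\bigr)^2\le2\,\E\sum_bp(b\mid a)^2+O(1/k_1)=\frac6{2m_a+3}+O(1/k_1).
\]
In stationarity, $m_a$ is beta-binomial with $k_1-k_0$ trials and parameters $(\frac12,k_0-2)$. So it tends to infinity in probability with $k_1$. The number of coarse edges is fixed, and therefore $\E\delta^2\to0$. This quantity does not depend on $n$. Choose $k_1$ so that $\E\delta^2\le1/16$.

\emph{Contraction.} Let $\phi$ be centred and non-zero, with $K\phi=\lambda\phi$ and $\lambda>0$. Let $\Lip(y)$ be the largest change in $\phi(y,u)$ when one coordinate of $u$ is changed. It is not identically zero, since otherwise $\phi$ would depend only on $y$ and we would have $K\phi=0$.

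Couple two steps from states which differ at one leaf. Use the same $Q$ and $y'$, the same moves for all other leaves, and an optimal coupling for that leaf. This gives
\[
\lambda\Lip(y)\le\E[\delta\,\Lip(y')\mid y]\le\E[\delta^2\mid y]^{1/2}\,\|\Lip\|.
\]
Squaring and averaging over $y$ gives $\lambda^2\le\E\delta^2\le1/16$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Give distinct names to the inner edges of a tree on $S_1$, and let interchanges preserve names. The resulting graph of named trees is connected. Indeed, the unnamed graph is connected, and five alternating interchanges at two adjacent inner edges can restore the tree while exchanging their names. These exchanges generate all permutations of the names.

This finite graph depends only on $k_1$, so it has a Poincar\'e constant $C(k_1)<\infty$. Applying its Poincar\'e inequality given $\G$ yields
\[
\|f_{S_1}-\E[f\mid\G]\|^2\le C(k_1)\,\D_{S_1}(f).
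\]
Assume that $f$ is centred. We have $\|f-f_{S_1}\|\le\|f-f_{S_0}\|$, because $\C_{S_0}$ is a function of $\C_{S_1}$. Lemma~\ref{lem:angle} gives $\|\E[f\mid\G]\|\le\|f-f_{S_0}\|+\frac12\|f\|$. By the triangle inequality,
\[
\tfrac12\|f\|\le2\|f-f_{S_0}\|+\bigl(C(k_1)\D_{S_1}(f)\bigr)^{1/2}.
\]
Squaring proves the claim, with $C_1=8C(k_1)$.
\end{proof}

\section{Decomposing a Loaded Interchange into Finer Ones}\label{sec:paths}

\begin{prop}[Logarithmic Gain]\label{prop:paths}
Let $S_1\subset S_2\subseteq[n]$, with $|S_1|=k_1\ge5$ and $|S_2|=k\ge16$. There is a constant $C_2$, depending only on $k_1$, such that
\[
\D_{S_1}(f)\le C_2\,\frac k{\log k}\,\D_{S_2}(f)\quad\text{for all }f.
\]
\end{prop}

\subsection{Emptying an Edge in Bundles}

Write $\xi=\C_{S_1}(T)$, $X=\C_{S_2}(T)$ and $F=f_{S_2}$. Then $f_{S_1}(\xi)=\E[F(X)\mid\xi]$.

Split $\D_{S_1}(f)$ according to the reduced tree $R=T|_{S_1}$, an inner edge $b$ of $R$, and one of the two interchanges at $b$. The number of terms depends only on $k_1$, so we fix one of them. Write $\E'$ for the expectation multiplied by the indicator of $\{T|_{S_1}=R\}$.

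Let $v$ be an end of $b$, and let $a$ be another edge of $R$ at $v$. The interchange exchanges the third branch at $v$ with one branch at the other end of $b$. Make this exchange in $X$, leaving the parts intact, and call the result $X^*$. Let $\xi^*$ be the corresponding loaded tree on $S_1$. The map $X\mapsto X^*$ is a bijection from the fibre of $\xi$ to that of $\xi^*$, and it preserves \eqref{eq:weight}. Thus
\begin{equation}\label{eq:fibre}
f_{S_1}(\xi^*)-f_{S_1}(\xi)=\E[F(X^*)-F(X)\mid\xi].
\end{equation}

For the rest of this section, we regard $a$ and $b$ as paths in the reduced tree on $S_2$, and all interchanges are loaded interchanges of that tree. Number the edges and the hanging subtrees along each path starting from $v$. The $d$th edge then immediately precedes the $d$th subtree.

Let $\ell_a$ and $\ell_b$ be the numbers of hanging subtrees in $X$. Given $\xi$, the two forests are independent and uniform, each on at most $k$ leaves.

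\begin{alg}[Emptying an Edge]\label{alg:empty}
Fix $j\ge2$. While at least $j$ subtrees hang from $b$, call the first $j$ of them $B_1,\dots,B_j$ and perform the following \emph{round}.
\begin{itemize}
\item \emph{Bundle.} For $d=j,j-1,\dots,2$, interchange at the $d$th edge of $b$ so that the subtrees in positions $d-1$ and $d$ become siblings.
\item \emph{Cross.} Interchange at the first edge of $b$ so that the bundle becomes the first subtree on $a$.
\item \emph{Unbundle.} Reverse the bundling along $a$, so that its first $j$ subtrees are $B_1,\dots,B_j$.
\end{itemize}
Then move the remaining subtrees from $b$ to $a$ by crossing them one at a time. The path $b$ is now a single edge. Finish by performing the required interchange at it.
\end{alg}

Let $V_j(X)$ be the sum of the absolute increments of $F$ during the algorithm. Started from $X^*$, with the same $a$ and $v$, the algorithm makes the same moves along $a$ and $b$. The two emptied states differ by the final interchange. Hence
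\begin{equation}\label{eq:twohalves}
|F(X^*)-F(X)|\le V_j(X)+V_j(X^*).
\end{equation}

\subsection{Congestion of the Paths}

For a state $Y$, let $G_d(Y)$ be the sum of $\Gamma_eF(Y)$ over the $d$th edges $e$ of $a$ and $b$, whenever these exist and are inner. Then
\begin{equation}\label{eq:Gsum}
\sum_d\E'G_d\le\D_{S_2}(f).
\end{equation}

\begin{lem}[Cost of Emptying]\label{lem:cost}
For every $j\ge2$,
\[
\E'\bigl[\E[V_j\mid\xi]^2\bigr]\le Ck\sum_{d\le j}\sqrt{d/j}\;\E'G_d+Cj\sqrt k\;\E'G_1.
\]
\end{lem}

\begin{proof}
Write $V_j=V'+V''$, where $V'$ is the contribution of the rounds.

\emph{The rounds.} Each interchange in a round has an endpoint $Y$ of the following form, for some $d\le j$ and one of the two paths. The subtree in position $d$ on that path is the bundle of $B_d,\dots,B_j$, and the interchange is at the $d$th edge. Its increment is therefore at most $G_d(Y)^{1/2}$. Each choice of $d$ and of the path occurs at most once per round.

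The root of $B_j$ lies at depth $j-d$ in this bundle. Let $Z(Y)$ be the number of vertices of the bundle at that depth, and let $\ell_a(Y)$ be the number of subtrees hanging from $a$ in $Y$. Put
\[
N(Y)=\bigl(1+\ell_a(Y)/j\bigr)Z(Y).
\]
Fix $d$ and the path. From $Y$, the position of the root of $B_j$ and the number of completed rounds, we can undo the algorithm and recover $X$, including its loads. The number of completed rounds is at most $\ell_a(Y)/j$. So at most $N(Y)$ pairs, consisting of a starting state and a round, lead to $Y$. All these starting states have the same probability as $Y$.

Below, $\sum$ runs over all interchanges in all rounds. The preceding count gives
\begin{equation}\label{eq:load}
\E'\sum\sqrt{d/j}\;\frac{G_d(Y)}{N(Y)}\le2\sum_{d\le j}\sqrt{d/j}\;\E'G_d.
\end{equation}

A vertex counted by $Z(Y)$ is either the root of $B_j$, or lies at a specified depth less than $j$ in one of $B_d,\dots,B_{j-1}$. A round takes place only if $\ell_b\ge j$. Lemma~\ref{lem:forest}(ii) then gives $\E[Z(Y)\mid\xi,\ell_a,\ell_b]\le2j$.

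There are at most $\ell_b/j$ rounds. In each of them, $1+\ell_a(Y)/j\le2(\ell_a+\ell_b)/j$. Also, $\sum_{d\le j}\sqrt{j/d}\le2j$. Using Lemma~\ref{lem:forest}(i), we obtain
\begin{equation}\label{eq:length}
\E\Bigl[\sum\sqrt{j/d}\;N(Y)\Bigm|\xi\Bigr]\le16\,\E[\ell_b(\ell_a+\ell_b)\mid\xi]\le Ck.
\end{equation}
Apply Cauchy--Schwarz given $\xi$, and then \eqref{eq:length} and \eqref{eq:load}. This bounds $\E'[\E[V'\mid\xi]^2]$ by the first term in the statement.

\emph{The remaining moves.} There are at most $j$ of these, all at the first edge of $b$. The state $Y$ before such a move determines $X$ once we know the total number of subtrees transferred so far. This number has at most $1+\ell_a(Y)$ possible values. Hence the sum of $G_1(Y)/(1+\ell_a(Y))$ over these moves has $\E'$-mean at most $\E'G_1$.

The sum of $1+\ell_a(Y)$ over them is at most $j(1+\ell_a+\ell_b)$, whose conditional mean given $\xi$ is at most $Cj\sqrt k$. Cauchy--Schwarz gives the second term.
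\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Put $J=\lfloor\frac14\log_2k\rfloor\ge1$, and average Lemma~\ref{lem:cost} over $j\in\{2,4,\dots,2^J\}$. For each $d$, the sum of $\sqrt{d/j}$ over powers of two $j\ge d$ is at most $4$. By \eqref{eq:Gsum}, the average is at most
\[
C\bigl(k/J+k^{3/4}\bigr)\D_{S_2}(f)\le C\frac{k}{\log k}\D_{S_2}(f).
\]
The same bound holds for the algorithm started from $X^*$. Equations \eqref{eq:fibre} and \eqref{eq:twohalves} hold for every $j$, so $\E'(f_{S_1}(\xi^*)-f_{S_1}(\xi))^2$ obeys a bound of this form too. It remains to sum over $R$, $b$ and the interchange.
\end{proof}

\section{Auxiliary Branching Process}\label{sec:branch}

\subsection{Constructing the Process}

A \emph{word} is a sequence $w=(x_1,\dots,x_\ell)\in(0,1)^\ell$, with $\ell\ge0$. We picture it as a path with edges $0,\dots,\ell$, whose interior vertices carry the letters. Let $dw$ be the sum over $\ell$ of Lebesgue measure on $(0,1)^\ell$. The empty word has mass one.

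For $r\in(0,1]$, cut the path at every letter which is at most $r$. Call the resulting sets of consecutive edges \emph{$r$-blocks}. Blocks split as $r$ increases.

\begin{defn}[Survival Probability]\label{def:H}
Fix $\rho\in(0,1]$. As $r$ runs from $\rho$ to $1$, kill each current $r$-block independently at rate $dr/(2r)$. An edge is \emph{alive} if no block containing it is ever killed. Let $H(w)$ be the probability that some edge is alive. Let $I_i(w)$ be the probability that edge $i$ is the only one alive.
\end{defn}

Contracting the edge $i$ gives a word $w^{(i)}$. If $i$ is the first or last edge, then the first or last letter is deleted. Otherwise, the two letters adjacent to $i$ are replaced by their minimum. If $\ell=0$, then no path remains, and we set $H(w^{(0)})=0$.

\begin{lem}[Contracting an Edge]\label{lem:contract}
For every word $w$ and edge $i$, we have $H(w)-H(w^{(i)})=I_i(w)$.
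\end{lem}

\begin{proof}
Two edges lie in the same $r$-block exactly when every letter between them exceeds $r$. Contracting a third edge does not affect this. So $H(w^{(i)})$ is the probability that some edge of $w$ other than $i$ is alive.
\end{proof}

\subsection{Total Influence}

\begin{prop}[Defect and Influence]\label{prop:branch}
For every $\rho\in(0,1]$,
\[
\int(1-H(w))\,dw\le\rho^{-1}\quad\text{and}\quad\int\sum_iI_i(w)^2\,dw\le2\rho^{\sqrt2-1}.
\]
\end{prop}

\begin{proof}
The words whose letters all exceed $r$ have total mass $\sum_\ell(1-r)^\ell=1/r$. Let $\mu_r$ be the normalised measure on them. Under $\mu_r$, the word is empty with probability $r$, and the smallest letter $x$ has density $r/x^2$ on $(r,1)$. Given $x$, the subwords on its two sides are independent with law $\mu_x$. In logarithmic time, the blocks thus form a Yule process with splitting rate $1$ and killing rate $1/2$.

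For such a word, run the killing from $r$ to $1$. Let $U$ be the probability that no edge is alive, and put $W=\sum_iI_i^2$. For the empty word, $1-U=\sqrt r$ and $W=r$. Otherwise, with primes referring to the two subwords,
\[
1-U=\sqrt{r/x}\,(1-U'U'')\quad\text{and}\quad W=(r/x)\bigl(W'U''^2+W''U'^2\bigr).
\]
Put $s=\log(1/r)$. Let $u_1(s)$, $u_2(s)$ and $g(s)$ be the means of $U$, $U^2$ and $W$ under $\mu_r$. Averaging the recursions gives
\begin{align*}
(1-u_1)(s)&=e^{-3s/2}+\int_0^se^{-3t/2}\,(1-u_1^2)(s-t)\,dt,\\
(1-2u_1+u_2)(s)&=e^{-2s}+\int_0^se^{-2t}\,(1-2u_1^2+u_2^2)(s-t)\,dt,\\
g(s)&=e^{-2s}+\int_0^se^{-2t}\,(2gu_2)(s-t)\,dt.
\end{align*}
Hence $u_1(0)=u_2(0)=0$, $g(0)=1$, and
\[
u_1'=(1-u_1)(\tfrac12-u_1),\qquad u_2'=u_1-2u_2+u_2^2,\qquad g'=-2(1-u_2)\,g.
\]
The first equation gives $u_1\le\frac12$. The second then gives $u_2'\le(1-u_2)^2-\frac12$, so $u_2\le1-1/\sqrt2$. The third now gives
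\[
g(s)\le e^{-\sqrt2s}=r^{\sqrt2}.
\]

Take $r=\rho$. A word with exactly $p$ letters below $\rho$ has $p+1$ blocks at that time. After integrating out those $p$ letters, the measure $dw$ becomes $\rho^{-1}\mu_\rho^{\otimes(p+1)}$. The blocks are killed independently. Therefore
\[
\int(1-H)\,dw=\frac1\rho\sum_{p\ge0}u_1^{p+1}\le\frac1\rho
\]
and
\[
\int\sum_iI_i^2\,dw=\frac1\rho\sum_{p\ge0}(p+1)\,g\,u_2^{p}=\frac{g}{\rho(1-u_2)^2}\le2\rho^{\sqrt2-1}.\qedhere
\]
\end{proof}

\section{Upper Bound for the Relaxation Time}\label{sec:upper}

\begin{proof}[Proof of the Upper Bound in Theorem~\ref{thm:main}(i)]
We choose the constants in the following order.
\begin{itemize}
\item Put $k_0=33\cdot64^2$.
\item Take $k_1$ and $C_1$ from Proposition~\ref{prop:two}, and then $C_2$ from Proposition~\ref{prop:paths}.
\item Choose $k_2>k_1$ with $33\cdot40\,C_1C_2/\log k_2\le1/4$.
\item Choose $\beta\in[\frac12,1)$ with $k_2^{1-\beta}\le2$.
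\item Choose $A$ with $\tau(m)\le Am^\beta$ for all $m<k_2$.
\end{itemize}
We prove by induction that $\tau(n)\le An^\beta$ for all $n$.

Let $n\ge k_2$. Choose nested sets $S_0\subset S_1\subset S_2$ of sizes $k_0,k_1,k_2$ uniformly at random. For each choice, Propositions~\ref{prop:two} and~\ref{prop:paths} give
\[
\Var f\le32\,\E\Var(f\mid\C_{S_0})+C_1C_2\frac{k_2}{\log k_2}\D_{S_2}(f).
\]
Average over the sets, and apply \eqref{eq:loc1} to $S_0$ and \eqref{eq:loc2} to $S_2$. We obtain
\[
\tau(n)\le An^\beta\Bigl(32\,(33/k_0)^\beta+33\cdot40\,C_1C_2\,\frac{k_2^{1-\beta}}{\log k_2}\Bigr)\le An^\beta\Bigl(\frac12+\frac12\Bigr).
\]
This completes the induction. By \eqref{eq:tau}, the upper bound holds with $\varepsilon=1-\beta$.
\end{proof}

\section{Lower Bound for the Relaxation Time}\label{sec:lower}

We treat the two walks together. For the flip walk, label the sides of the polygon by a uniform bijection with $[n]$, independent of the walk. Every phylogenetic tree on $[n]$ has $2^{n-2}$ plane embeddings, so the labelled dual of a uniform triangulation is a uniform tree.

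In both cases, then, $T_t$ is a uniform tree for each $t$. A step is an interchange at a uniform inner edge $e$, and $(T_0,e)$ and $(T_1,e)$ have the same law. Let $q(T)$ be the quartet of the leaves $1,2,3,4$. By symmetry of the labels,
\begin{equation}\label{eq:dq}
\E\,d_Q(T_0,T_t)=\Prob\bigl(q(T_t)\ne q(T_0)\bigr).
\end{equation}

\subsection{The Word of a Quartet}

Give each leaf $i\ge5$ a \emph{clock} $\zeta_i\in(0,1)$, with $\Prob(\zeta_i\le x)=x^2$. The clocks are independent of each other and of everything else, and they do not change during the walk.

The \emph{bridge} of $T$ is the path between the two branch points of the subtree spanned by $1,2,3,4$. Orient it away from leaf $1$. At each interior vertex of the bridge, write the smallest clock among the leaves hanging from that vertex. This defines a word $w(T)$, whose edges are those of the bridge.

\begin{lem}[Law of the Word]\label{lem:word}
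The law of $w(T)$ has density at most $Cn^{-1/2}$ with respect to $dw$.
\end{lem}

\begin{proof}
Weight a rooted tree by the probability that all its clocks exceed $x$. The generating function becomes $B(z(1-x^2))$. Weighting instead by the density of its smallest clock at $x$ gives
\[
b_x(z)=-\frac{\partial}{\partial x}B\bigl(z(1-x^2)\bigr)=\frac{zx}{\sqrt{1-z(1-x^2)}}.
\]
This series has non-negative coefficients, and their sum is $b_x(1)=1$.

A tree on $[n]$ consists of one of three quartets and five forests, one on each edge of the quartet. Together the forests carry $m=n-4$ leaves. The density of $w(T)$ at $(x_1,\dots,x_\ell)$ is therefore
\[
\frac{[z^m]\,(1-z)^{-2}\prod_{i}b_{x_i}(z)}{[z^m]\,(1-z)^{-5/2}}\le\frac{m+1}{c\,(m+1)^{3/2}}\le Cn^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Persistence of the Quartet}

\begin{proof}[Proof of Theorem~\ref{thm:persist}]
The quartet changes in a given step only if the bridge is a single edge and that edge is chosen. By Lemma~\ref{lem:word}, this has probability at most $Cn^{-3/2}$. For $t\le n$, the union bound gives the theorem, since
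\[
t\,n^{-3/2}\le n^{-1/2}(t/n)^{1/\sqrt2}=(t/n^\alpha)^{1/\sqrt2}.
\]

Now let $t>n$, and put $\rho=(n/t)^{1/\sqrt2}$ in Definition~\ref{def:H}. Identify the three possible quartets with the standard basis of $\mathbb R^3$, and define
\[
f(T)=H(w(T))\,q(T).
\]
The same definition applies to the tree $T/e$ obtained by contracting an inner edge. The exception is when $e$ is the whole bridge, and then we set $f(T/e)=0$. Reversing a word does not change $H$, so the orientation of the bridge plays no role.

If $e$ is not on the bridge, then contracting it changes neither the quartet nor the set of leaves hanging from any interior vertex of the bridge. So $f(T/e)=f(T)$. If $e$ is edge $i$ of the bridge, then Lemma~\ref{lem:contract} gives $|f(T)-f(T/e)|=I_i(w(T))$.

A step at $e$ satisfies $T_0/e=T_1/e$. Hence, by Lemma~\ref{lem:word} and Proposition~\ref{prop:branch},
\[
\E|f(T_1)-f(T_0)|^2\le4\,\E|f(T_0)-f(T_0/e)|^2=\frac4{n-3}\,\E\sum_iI_i(w(T))^2\le Cn^{-3/2}\rho^{\sqrt2-1}.
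\]
The same two results give
\[
\E|f(T)-q(T)|^2\le\E\bigl(1-H(w(T))\bigr)\le Cn^{-1/2}\rho^{-1}.
\]

Given the clocks and the labelling, the walk is stationary and reversible. Since $1-\lambda^t\le t(1-\lambda)$ for $\lambda\in[-1,1]$, the spectral decomposition gives
\[
\E|f(T_t)-f(T_0)|^2\le t\,\E|f(T_1)-f(T_0)|^2.
\]
Distinct quartets are at distance $\sqrt2$. The triangle inequality now yields
\[
\Prob\bigl(q(T_t)\ne q(T_0)\bigr)\le Cn^{-1/2}\Bigl(\rho^{-1}+\frac tn\,\rho^{\sqrt2-1}\Bigr)=2Cn^{-1/2}(t/n)^{1/\sqrt2}.
\]
Together with \eqref{eq:dq}, this proves the theorem.
\end{proof}

\subsection{From Persistence to Relaxation}

\begin{lem}[Independent States Are Far Apart]\label{lem:far}
Let $T$ and $T'$ be independent uniform states of either walk. Then $\E\,d_Q(T,T')\ge c$ for all large $n$.
\end{lem}

\begin{proof}
For phylogenetic trees, the expectation is $2/3$.

For triangulations, take four sides $s_1,s_2,s_3,s_4$ in cyclic order. They split the vertices of the polygon into four arcs. For a proportion at least $c$ of the choices, each arc contains at least $n/8$ vertices. Fix such a choice.

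Consider a triangle with one vertex in each of the three arcs which meet $s_1$ or $s_2$. It separates $s_1$, $s_2$ and $s_3$ from each other, so a triangulation contains at most one such triangle. Its presence forces the quartet $s_1s_2\,|\,s_3s_4$.

The Catalan numbers satisfy $\mathrm{Cat}_m\asymp4^m(m+1)^{-3/2}$. A triangle which cuts the boundary into $n_1$, $n_2$ and $n_3$ sides is therefore present with probability
\[
\mathrm{Cat}_{n_1-1}\mathrm{Cat}_{n_2-1}\mathrm{Cat}_{n_3-1}/\mathrm{Cat}_{n-2}\ge cn^{-3}.
\]
There are at least $(n/8)^3$ triangles of the required form. So the quartet $s_1s_2\,|\,s_3s_4$ has probability at least $c$. The same holds for $s_2s_3\,|\,s_4s_1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the Lower Bounds in Theorem~\ref{thm:main}]
Let $t$ be an odd integer in $[\trel,\trel+2]$. Every non-trivial eigenvalue $\lambda$ then satisfies $\lambda^t\le e^{-1}$. Hence, for every real function $h$ of the state,
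\[
\E\bigl(h(T_t)-h(T_0)\bigr)^2\ge(1-e^{-1})\,\E\bigl(h(T')-h(T)\bigr)^2,
\]
where $T$ and $T'$ are independent and uniform. Apply this to the indicator of each quartet on each set of four leaves, and sum. Lemma~\ref{lem:far} and Theorem~\ref{thm:persist} give
\[
c\le\E\,d_Q(T_0,T_t)\le C\,(t/n^\alpha)^{1/\sqrt2}
\]
for all large $n$. So $\trel+2\ge cn^\alpha$. Since $\trel\ge1/2$ always, decreasing $c$ gives $\trel\ge cn^\alpha$ for all $n\ge4$.
\end{proof}

\begin{thebibliography}{AFST26}

\bibitem[Ald94]{Ald94} D.~Aldous (1994). Triangulating the circle, at random. \emph{Amer. Math. Monthly} \textbf{101}, 223--233.

\bibitem[Ald00]{Ald00} D.~Aldous (2000). Mixing time for a Markov chain on cladograms. \emph{Combin. Probab. Comput.} \textbf{9}, 191--204.

\bibitem[Ald]{Ald03} D.~Aldous. Mixing times for the branch rotation chain on cladograms (or the triangulation walk). Open problem, author's web page.

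\bibitem[AFST26]{AFST26} V.~L.~Alev, D.~Frishberg, M.~Sarantis and P.~Tetali (2026). Faster mixing for triangulations via transport flows. Preprint.

\bibitem[Alo26]{Alo26} G.~Alon (2026). Spectral comparison on Specht modules and mixing of the interchange process. arXiv:2610.22151.

\bibitem[BB90]{BB90} M.~T.~Barlow and R.~F.~Bass (1990). On the resistance of the Sierpi\'nski carpet. \emph{Proc. Roy. Soc. London Ser. A} \textbf{431}, 345--360.

\bibitem[DH98]{DH98} P.~Diaconis and S.~Holmes (1998). Matchings and phylogenetic trees. \emph{Proc. Natl. Acad. Sci. USA} \textbf{95}, 14600--14602.

\bibitem[DH02]{DH02} P.~Diaconis and S.~Holmes (2002). Random walks on trees and matchings. \emph{Electron. J. Probab.} \textbf{7}, no.~6.

\bibitem[DSC93]{DSC93} P.~Diaconis and L.~Saloff-Coste (1993). Comparison theorems for reversible Markov chains. \emph{Ann. Appl. Probab.} \textbf{3}, 696--730.

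\bibitem[EF23]{EF23} D.~Eppstein and D.~Frishberg (2023). Improved mixing for the convex polygon triangulation flip walk. \emph{Proc. ICALP 2023}.

\bibitem[HKS26]{HKS26} J.~Hermon, G.~Kozma and J.~Salez (2026). Universality of cutoff for the exclusion process. arXiv:2609.31187.

\bibitem[LP17]{LP17} D.~A.~Levin and Y.~Peres (2017). \emph{Markov Chains and Mixing Times}, 2nd edition. American Mathematical Society.

\bibitem[MT99]{MT99} L.~McShine and P.~Tetali (1999). On the mixing time of the triangulation walk and other Catalan structures. \emph{DIMACS Ser. Discrete Math. Theoret. Comput. Sci.} \textbf{43}, 147--160.

\bibitem[MRS99]{MRS99} M.~Molloy, B.~Reed and W.~Steiger (1999). On the mixing rate of the triangulation walk. \emph{DIMACS Ser. Discrete Math. Theoret. Comput. Sci.} \textbf{43}, 179--190.

\bibitem[OT21]{OT21} S.~Olesker-Taylor (2021). Cutoff for rewiring dynamics on perfect matchings. arXiv:2108.11890.

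\bibitem[R\'em85]{Rem85} J.-L.~R\'emy (1985). Un proc\'ed\'e it\'eratif de d\'enombrement d'arbres binaires et son application \`a leur g\'en\'eration al\'eatoire. \emph{RAIRO Inform. Th\'eor.} \textbf{19}, 179--195.

\bibitem[Sch02]{Sch02} J.~Schweinsberg (2002). An $O(n^2)$ bound for the relaxation time of a Markov chain on cladograms. \emph{Random Structures Algorithms} \textbf{20}, 59--70.

\bibitem[SHK14]{SHK14} D.~A.~Spade, R.~Herbei and L.~S.~Kubatko (2014). A note on the relaxation time of two Markov chains on rooted phylogenetic tree spaces. \emph{Statist. Probab. Lett.} \textbf{84}, 247--252.

\bibitem[Tey26]{Tey26} L.~Teyssier (2026). Cutoff profiles for conjugacy invariant random walks on symmetric groups. arXiv:2605.28770.

\end{thebibliography}

\end{document}
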